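\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\ra}{\rightarrow}

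\begin{document}

\begin{abstract}
We prove that a lower bound on sectional curvature puts no restriction
on the homological monodromy of a collapse to a circle whose fiber is a
power of a sphere, and that every smooth $S^3\times S^3$-bundle over
the circle can be collapsed to its base. Over an arbitrary closed base,
we collapse the bundles with fiber $G^k$, for $G$ a compact Lie group,
that come from homomorphisms to the automorphism group of a free group.
In particular, a collapse with simply connected fibers can have
hyperbolic or exotic monodromy.
\end{abstract}

\title{The Monodromy of Collapsed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}
When closed manifolds converge to a closed manifold $B$, with a lower
bound on sectional curvature, they eventually fiber over $B$
\cite{Yamaguchi}. A basic problem of collapsing theory is to say which
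fiber bundles arise. If the curvature is also bounded above then the
fibers are infranilmanifolds and the structure group is affine
\cite{CFG}. The new feature of a one-sided bound is that the fibers may
be simply connected. In dimension three this means a $2$-sphere, and the
structure group can be taken to be compact.

In this paper we show that in higher dimensions, simply connected fibers
can be glued together with as much freedom as tori. Their monodromy can
be hyperbolic, and it can be an exotic diffeomorphism supported in a
disk. For powers of a sphere we find all of the homological monodromies
that occur over a circle. For $S^3\times S^3$ we find all of the smooth
ones.

We do not prove a higher-dimensional version of the graph manifold
theorem of \cite{Kleiner-Lott}, and we say nothing new about which
manifolds can be fibers. Our results describe a phenomenon for which any
such theorem will have to make room.

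\subsection{Statement of results}
We first specify the kind of collapse that we construct.

\begin{definition}\label{def-collapsible}
Let $p:M\ra B$ be a smooth fiber bundle whose base and fiber are closed
connected manifolds. We call it {\em collapsible} if for each Riemannian
metric $g_B$ on $B$, there are a number $C<\infty$ and Riemannian
metrics $\{g_\eps\}_{\eps\in(0,1]}$ on $M$ such that
\begin{enumerate}
\item The sectional curvature of $g_\eps$ is at least $-C$.
\item $p:(M,g_\eps)\ra(B,g_B)$ is a Riemannian submersion.
\item Each fiber, with the induced metric, has nonnegative sectional
curvature and diameter at most $C\eps$.
\end{enumerate}
\end{definition}

In this situation $(M,g_\eps)$ converges to $(B,g_B)$ in the
Gromov-Hausdorff topology as $\eps\ra0$. After a fixed rescaling, the
curvature is at least $-1$ and the diameter stays bounded.

\begin{theorem}\label{thm-spheres}
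Put $F=(S^m)^k$, where $m,k\ge1$. Let $\OO\subset\GL_k(\Z)$ be the group
of those automorphisms of $H_m(F;\Z)$ that are induced by homotopy
equivalences of $F$. Suppose that $B$ is a closed connected manifold and
that $\theta:\pi_1(B)\ra\OO$ is a homomorphism which factors through a
free group. Then there is a collapsible bundle over $B$, with fiber $F$,
whose monodromy on $H_m(F;\Z)$ is $\theta$.
\end{theorem}

If $m$ is odd then $\OO$ has finite index in $\GL_k(\Z)$, and it is the
whole group when $m\in\{1,3,7\}$. Thus every element of $\OO$ occurs
over a circle, and every finitely generated subgroup of $\OO$ occurs
over a surface. Taking $m$ large, one obtains hyperbolic monodromy with
fibers that are as highly connected as one likes.

When the fiber is a power of a Lie group, the assumption about factoring
through a free group can be dropped. Let $\FF_k$ be the free group of
rank $k$. The group $\Aut(\FF_k)$ acts on $G^k=\Hom(\FF_k,G)$ by
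diffeomorphisms, called {\em word maps}.

\begin{theorem}\label{thm-lie}
Let $G$ be a compact connected Lie group, let $k\ge2$ and let $B$ be a
closed connected manifold. For every homomorphism
$\rho:\pi_1(B)\ra\Aut(\FF_k)$, the flat bundle
\begin{equation}
(\widetilde B\times G^k)/\pi_1(B)\ra B
\end{equation}
is collapsible.
\end{theorem}

In the first interesting dimension, this gives a statement at the level
of diffeomorphisms.

\begin{theorem}\label{thm-seven}
\mbox{}
\begin{enumerate}
\item Every smooth $S^3\times S^3$-bundle over $S^1$ is collapsible.
\item Let $M$ be a closed smooth $7$-manifold with $\pi_1(M)\cong\Z$,
whose universal cover is homotopy equivalent to $S^3\times S^3$. Then
$M$ collapses to a circle with a lower sectional curvature bound.
\item In the space of nonnegatively curved metrics on $S^3\times S^3$,
the path component of the product of the round metrics is preserved by
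every diffeomorphism.
\end{enumerate}
\end{theorem}

For instance, part (2) applies to $(S^1\times S^3\times S^3)\#\Sigma$,
for any homotopy $7$-sphere $\Sigma$.

The monodromy is not free of cost. It is paid for by the length of the
base.

\begin{proposition}\label{prop-length}
Let $f$ be a diffeomorphism of a closed simply connected manifold $F$.
Suppose that the mapping torus of $f$ has metrics with sectional
curvature at least $-1$ that converge to a circle of length $L$. Then
every eigenvalue $\mu$ of $f^*$ on $H^j(F;\C)$ satisfies
\begin{equation}
\big|\log|\mu|\big|\le jL.
\end{equation}
\end{proposition}

By passing to the cyclic covers of one of our hyperbolic examples, one
sees that the linear dependence on $L$ cannot be improved.

\subsection{Motivation}
The proof of Perelman's collapsing theorem in \cite{Kleiner-Lott} has
two parts. One finds local models, which are complete nonnegatively
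curved manifolds, and then one assembles them into fibrations. In
dimension three the topology of the assembly is governed by the
diffeomorphism groups of circles and surfaces. To carry out such a
program in higher dimensions, one would like to know in advance which
structure groups are needed.

There is a natural guess. A bundle with a nonnegatively curved fiber,
whose structure group is a compact group of isometries, can be collapsed
to its base \cite{Fukaya-Yamaguchi}. Conversely, for a lower bound on
the {\em curvature operator} and under further curvature hypotheses,
Lott reduced the structure group of the simply connected part of the
fiber to a compact group \cite{Lott}. For sectional curvature one must
at least allow iterated bundles, which produce unipotent monodromy. But
Kapovitch, Petrunin and Tuschmann showed that an almost nonnegatively
curved manifold has a finite cover which is a nilpotent space
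\cite{KPT}. So one might expect that hyperbolic monodromy is a privilege
of tori and nilmanifolds.

Our results show that this is not so. The example given in \cite{KPT} of
a manifold which is not almost nonnegatively curved is the mapping torus
of
\begin{equation}\label{eqn-anosov}
S^3\times S^3\ra S^3\times S^3,\qquad (x,y)\mapsto(xy,yxy).
\end{equation}
By Theorem \ref{thm-seven} it collapses to a circle. In this respect it
behaves like a Sol $3$-manifold.

\subsection{Aspects of the proof}

\subsubsection{An example}
It is convenient to describe a Riemannian metric by its dual, which we
call a cometric. On $S^3\times S^3$, let $q_1$ and $q_2$ be the round
cometrics of the two factors. Put $q_{12}=\sum_a X_a\otimes X_a$, where
$X_1,X_2,X_3$ are the generators of the action $g\cdot(x,y)=(gx,gy)$
corresponding to an orthonormal basis of the Lie algebra. If $a,b,c>0$
then
\begin{equation}\label{eqn-triangle}
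a\,q_1+b\,q_2+c\,q_{12}
\end{equation}
is the cometric of a quotient of a product of three round spheres. Hence
it is nonnegatively curved.

The cometric (\ref{eqn-triangle}) remains nondegenerate if one of the
three weights vanishes. When $c=0$ it is a product. When $b=0$ it is
again a product, but in different coordinates: $q_1+q_{12}$ is the image
of $q_1+q_2$ under the shear $(x,y)\mapsto(yx,y)$. Thus a segment of
nonnegatively curved metrics joins the product metric to its image under
a shear. By repeating this, one can move by any word in the shears.

\subsubsection{Varying the weights}
A path of nonnegatively curved fiber metrics is not enough. If the
fibers are scaled by $\eps$ then the mixed components of the curvature
tensor are generally of order $\eps^{-1}$, and near a flat plane of the
fiber there is no positive term to absorb them.

We get around this by varying the weights before taking the quotient,
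where the metric is a multiply warped product and the dangerous
components vanish. The price is that when a weight $\ell$ tends to zero,
a warping function blows up, and the warped product acquires curvature
of order $\ell^{-1}$. However, a horizontal unit vector has a component
of order only $\ell^{1/2}$ in the offending factor. The two effects
cancel.

\subsubsection{Gluing}
The cometrics (\ref{eqn-triangle}) form a convex cone, so they can be
combined using a partition of unity. What remains is the combinatorial
question of how such cones overlap. For the fiber $G^k$ there is a cone
for each marked graph of rank $k$, with one weight for each edge. The
cone (\ref{eqn-triangle}) belongs to the theta graph. Setting a weight
equal to zero amounts to collapsing an edge. Hence the pattern of
overlaps is that of the basepointed version of Outer space, which is
contractible.

\subsection{Outline of the proof}
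In Section \ref{sec-cones} we define the cones. Section
\ref{sec-estimate} has the curvature estimate. In Section
\ref{sec-gluing} we organize the cones into a simplicial complex
$\K(F)$, and show that a flat bundle is collapsible whenever the
universal cover of its base maps equivariantly to $\K(F)$. Sections
\ref{sec-lie} and \ref{sec-spheres} produce such maps. Theorem
\ref{thm-seven} is deduced in Section \ref{sec-seven}. Section
\ref{sec-length} is independent of the others.

\subsubsection{What's new in this paper}
The individual fiber metrics are obtained by Cheeger's quotient
construction \cite{Cheeger}, and we claim no novelty for them. The
description of $G^k$ as a space of connections on a graph, modulo gauge
transformations, is familiar from lattice gauge theory; see \cite{Baez}.
The new points are the identification of the faces of different Cheeger
cones with one another, and a curvature bound that persists as one
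crosses a face. To our knowledge, there were no previous examples of
collapse to a circle, with a lower sectional curvature bound, having
simply connected fibers and hyperbolic monodromy.

The manifolds in Theorem \ref{thm-lie} have a $G$-action, by
conjugation. When $G$ is nonabelian, one could already make their volume
small by shrinking the orbits. The content of the theorem is that the
whole fiber can be shrunk.

\subsubsection{A sketch of the history}
The fibration theorem under a lower curvature bound is due to Yamaguchi
\cite{Yamaguchi}, and the topology of the fibers was studied in
\cite{Fukaya-Yamaguchi,KPT}. Proposition \ref{prop-length} is a
quantitative form of the gradient flow argument of \cite{KPT}. Mapping
tori such as that of (\ref{eqn-anosov}) are also considered by Kapovitch
and Wilking \cite{Kapovitch-Wilking}, under a lower bound on Ricci
curvature. Outer space was introduced by Culler and Vogtmann
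\cite{Culler-Vogtmann}, and its basepointed version was developed by
Hatcher and Vogtmann \cite{Hatcher,Hatcher-Vogtmann}. The relation
between word maps and the mapping class group of $S^3\times S^3$ was
found by Fried \cite{Fried}, building on work of Kreck \cite{Kreck}; see
also \cite{Krylov,Verjovsky}. The action of the diffeomorphisms of
$S^m\times\cdots\times S^m$ on homology was determined by Lucas and
Saeki \cite{Lucas-Saeki}.

\section{Notation and conventions}

Manifolds, maps and tensors are smooth, unless we say otherwise. The
letter $F$ always denotes a closed connected manifold.

A {\em cometric} is a positive definite section of the second symmetric
power of the tangent bundle. We identify it with the dual Riemannian
metric when speaking of its curvature. Contravariant tensors are pushed
forward by diffeomorphisms.

If a compact Lie group $K$ with a bi-invariant metric acts on $F$ then
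the {\em Casimir tensor} of the action is $\sum_aX_a\otimes X_a$, where
$\{X_a\}$ are the vector fields generated by an orthonormal basis of the
Lie algebra. It does not depend on the basis.

Given a homomorphism $\rho:\pi_1(B)\ra\Diff(F)$, we write $M_\rho$ for
the quotient of $\widetilde B\times F$ by the action
$\gamma\cdot(b,x)=(\gamma b,\rho(\gamma)x)$. It is a bundle over $B$.

Our sign convention is that $R(X,Y,Y,X)$ is the sectional curvature of
an orthonormal pair $X,Y$.

\section{Preliminaries}

\subsection{Submersions and warped products}
A submersion between Riemannian manifolds is a Riemannian submersion
precisely when its differential carries the cometric of the domain, at
each point, to the cometric of the target. In that case the curvature of
a plane in the target is at least the curvature of its horizontal lift
\cite{ONeill}.

Let $(U,g_U)$ and $\{(G_e,b_e)\}_{e\in E}$ be Riemannian manifolds, with
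$E$ finite, and let $\{f_e\}_{e\in E}$ be positive functions on $U$.
Give $U\times\prod_eG_e$ the metric $g_U+\sum_ef_e^2\,b_e$. We write a
tangent vector as $X=X_0+\sum_eX_e$, and measure all of its components
in this metric.

\begin{lemma}\label{lem-warped}
Put $H_e=f_e^{-1}\nabla^2f_e$ and $N_e=f_e^{-1}\nabla f_e$. If each
$b_e$ has nonnegative sectional curvature then
\begin{align}\label{eqn-warped}
&R(X,Y,Y,X)\ge R_U(X_0,Y_0,Y_0,X_0)\\
&\quad-\sum_e\Big(H_e(X_0,X_0)|Y_e|^2+H_e(Y_0,Y_0)|X_e|^2
-2H_e(X_0,Y_0)\langle X_e,Y_e\rangle\Big)\notag\\
&\quad-\sum_{e,e'}\langle N_e,N_{e'}\rangle
\Big(|X_e|^2|Y_{e'}|^2
-\langle X_e,Y_e\rangle\langle X_{e'},Y_{e'}\rangle\Big).\notag
\end{align}
\end{lemma}

\begin{proof}
The slices $U\times\{\text{pt}\}$ are totally geodesic. The slices
$\{\text{pt}\}\times\prod_eG_e$ have nonnegative intrinsic curvature,
and their second fundamental form is
\begin{equation}
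(V,W)\mapsto-\sum_e\langle V_e,W_e\rangle N_e.
\end{equation}
This form is parallel, the normal bundle is flat and the shape operators
commute. By the Codazzi and Ricci equations, the only nonzero components
of $R$, up to symmetries, are those with four entries tangent to $U$,
those with no entry tangent to $U$, and
\begin{equation}
R(X_0,V,W,Y_0)=-\sum_eH_e(X_0,Y_0)\langle V_e,W_e\rangle.
\end{equation}
The last of these gives the second line of (\ref{eqn-warped}). The Gauss
equation gives the third line, together with the intrinsic curvature of
the slice, which we discard.
\end{proof}

\subsection{Marked graphs}
A {\em marked graph} of rank $k$ is a finite connected graph $\Ga$, with
a base vertex $\star$ and an isomorphism
$\nu:\FF_k\ra\pi_1(\Ga,\star)$. The base vertex is required to have
valence at least two, and the other vertices to have valence at least
three. Marked graphs are identified if they differ by a graph
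isomorphism that respects the base vertices and the markings.

Collapsing each component of a forest in $\Ga$ to a point gives another
marked graph. This relation makes the set of marked graphs into a poset.
Let ${\mathcal A}_k$ be the simplicial complex whose simplices are the
finite chains. The group $\Aut(\FF_k)$ acts on it by
$\phi\cdot(\Ga,\nu)=(\Ga,\nu\circ\phi^{-1})$.

\begin{theorem}[\cite{Hatcher,Hatcher-Vogtmann}]\label{thm-spine}
The complex ${\mathcal A}_k$ is contractible.
\end{theorem}

\subsection{Diffeomorphisms of $S^3\times S^3$}
The next result is only used in Section \ref{sec-seven}.

\begin{theorem}[\cite{Fried}]\label{thm-fried}
Every diffeomorphism of $S^3\times S^3=\Hom(\FF_2,S^3)$ is isotopic to
the word map of an element of $\Aut(\FF_2)$.
\end{theorem}

To indicate where this comes from, word maps induce all of $\GL_2(\Z)$
on $H_3$. By \cite{Kreck}, the group of isotopy classes that act
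trivially on $H_3$ is an extension of $\Z^2$ by the group
$\Theta_7\cong\Z/28$ of homotopy $7$-spheres. The word maps
$(x,y)\mapsto(yxy^{-1},y)$ and $(x,y)\mapsto(x,xyx^{-1})$ give a basis
of $\Z^2$, and their commutator generates $\Theta_7$
\cite{Fried,Krylov}.

\section{Cones of nonnegatively curved metrics}\label{sec-cones}

In this section we isolate the property of the family
(\ref{eqn-triangle}) that is needed for the curvature estimate.

Let $\{(G_e,b_e)\}_{e\in E}$ be a finite collection of compact Lie
groups with bi-invariant metrics. Put $P=\prod_eG_e$. We regard the
cometric $b_e^*$ of $G_e$ as a degenerate tensor on $P$.

\begin{definition}\label{def-system}
A {\em system} on $F$ is a surjective submersion $\pi:P\ra F$, with $P$
as above, for which there are tensors $\{q_e\}_{e\in E}$ on $F$
satisfying
\begin{equation}
d\pi_a\big(b_e^*(a)\big)=q_e(\pi(a))
\end{equation}
for all $a\in P$ and $e\in E$. The {\em cone} of the system is the set
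of positive definite tensors of the form $\sum_e\ell_eq_e$, with each
$\ell_e$ a nonnegative constant.
\end{definition}

A cone is convex. It contains $\sum_eq_e$, since $\pi$ is a submersion.
A diffeomorphism of $F$ carries cones to cones.

\begin{lemma}\label{lem-nonneg}
Each element of a cone has nonnegative sectional curvature.
\end{lemma}

\begin{proof}
If all of the weights are positive then $\pi$ is a Riemannian submersion
from $(P,\sum_e\ell_e^{-1}b_e)$, which is nonnegatively curved. The
general case follows by taking a smooth limit.
\end{proof}

\section{The curvature estimate}\label{sec-estimate}

We now let the weights depend on a point of the base. They are allowed
to vanish.

\begin{proposition}\label{prop-estimate}
Fix a system on $F$ and a Riemannian manifold $(U,g_U)$. Let
$\ell_e:U\ra[0,\infty)$ be smooth functions such that
$\sum_e\ell_e(b)\,q_e$ is positive definite for every $b\in U$, and let
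$h_b$ be the dual metric on $F$. Then for each compact set $Z\subset U$,
there is a number $C<\infty$ so that for all $\eps>0$, the metric
\begin{equation}\label{eqn-geps}
g_\eps=g_U+\eps^2h_b
\end{equation}
has sectional curvature at least $-C$ on $Z\times F$.
\end{proposition}

\begin{proof}
By compactness, there is some $c>0$ so that
\begin{equation}\label{eqn-c}
\sum_e\ell_e(b)\,q_e\ge c\sum_eq_e
\end{equation}
for $b\in Z$. There is also some $\Lambda<\infty$ so that on $Z$, the
sectional curvature of $g_U$ is at least $-\Lambda$ and
\begin{equation}\label{eqn-Lambda}
\ell_e+1\le\Lambda,\qquad|\nabla^2\ell_e|\le\Lambda,\qquad
|\nabla\ell_e|^2\le\Lambda\,\ell_e.
\end{equation}
To see the last inequality, follow a geodesic from $b\in Z$ in the
direction of $-\nabla\ell_e$. For suitable constants $A$ and $t_0$, we
have
\begin{equation}
0\le\ell_e(b)-t\,|\nabla\ell_e(b)|+\tfrac12At^2
\end{equation}
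whenever $t\in[0,t_0]$. After increasing $A$, we can take
$t=|\nabla\ell_e(b)|/A$. This gives $|\nabla\ell_e|^2\le2A\ell_e$.

Replace each $\ell_e$ by $\ell_e+\delta$, where $\delta\in(0,1)$. Then
(\ref{eqn-c}), the last two inequalities of (\ref{eqn-Lambda}) and the
bound $\ell_e\le\Lambda$ still hold. For fixed $\eps$, the resulting
metrics converge smoothly to $g_\eps$ as $\delta\ra0$. Hence it suffices
to treat the case of positive weights, with a constant $C$ that depends
only on $c$, $\Lambda$ and $|E|$.

Put $f_e=\eps\,\ell_e^{-1/2}$ and give $U\times P$ the metric
$g_U+\sum_ef_e^2\,b_e$. Then $\Id\times\pi$ is a Riemannian submersion
onto $(U\times F,g_\eps)$. We estimate the curvature of a horizontal
plane over $Z$.

We first bound the components of a horizontal vector $X$. The part
$\sum_eX_e$ is metrically dual to $\pi^*\xi$, for some covector $\xi$ on
$F$. Therefore $|X_e|^2=\eps^{-2}\ell_e\,q_e(\xi,\xi)$. Summing over the
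factors and using (\ref{eqn-c}) gives
$|X|^2\ge c\,\eps^{-2}q_e(\xi,\xi)$ for each $e$. Thus
\begin{equation}\label{eqn-small}
|X_e|^2\le\frac{\ell_e}{c}\,|X|^2.
\end{equation}

Next, in the notation of Lemma \ref{lem-warped},
\begin{equation}
N_e=-\frac{\nabla\ell_e}{2\ell_e},\qquad
H_e=\frac{3\,d\ell_e\otimes d\ell_e}{4\ell_e^2}
-\frac{\nabla^2\ell_e}{2\ell_e}.
\end{equation}
These do not involve $\eps$. By (\ref{eqn-Lambda}),
\begin{equation}\label{eqn-large}
|N_e|^2\le\frac{\Lambda}{4\ell_e},\qquad
|H_e|\le\frac{5\Lambda}{4\ell_e}.
\end{equation}

Now let $X,Y$ be horizontal and orthonormal. The first term on the
right-hand side of (\ref{eqn-warped}) is at least $-\Lambda$. By
(\ref{eqn-small}) and (\ref{eqn-large}), each summand on the second line
has absolute value at most
\begin{equation}
\frac{5\Lambda}{4\ell_e}\cdot\frac{4\ell_e}{c}=\frac{5\Lambda}{c},
\end{equation}
and each summand on the third line has absolute value at most
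\begin{equation}
\frac{\Lambda}{4\sqrt{\ell_e\ell_{e'}}}\cdot
\frac{2\ell_e\ell_{e'}}{c^2}\le\frac{\Lambda^2}{2c^2}.
\end{equation}
By O'Neill's inequality, we can take
\begin{equation}
C=\Lambda+\frac{5|E|\Lambda}{c}+\frac{|E|^2\Lambda^2}{2c^2}.
\end{equation}
This proves the proposition.
\end{proof}

\section{Gluing over the base}\label{sec-gluing}

\begin{definition}
Let $\K(F)$ be the simplicial complex whose vertices are the cometrics
on $F$ that lie in some cone, and in which finitely many vertices span a
simplex if they lie in a common cone. We give $\K(F)$ the weak topology.
\end{definition}

The group $\Diff(F)$, considered as a discrete group, acts simplicially
on $\K(F)$.

\begin{proposition}\label{prop-gluing}
Let $B$ be a closed connected manifold and let
$\rho:\pi_1(B)\ra\Diff(F)$ be a homomorphism. If there is a continuous
$\rho$-equivariant map $\tau:\widetilde B\ra\K(F)$ then $M_\rho\ra B$ is
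collapsible.
\end{proposition}

\begin{proof}
Choose a finite cover $\{U_\alpha\}$ of $B$ by small open balls, with
lifts $\widetilde U_\alpha\subset\widetilde B$, so that
$\tau(\widetilde U_\alpha)$ is contained in the open star of a vertex
$Q_\alpha$ of $\K(F)$. Let $\{\chi_\alpha\}$ be a smooth partition of
unity with $\operatorname{supp}(\chi_\alpha)\subset U_\alpha$. For
$\gamma\in\pi_1(B)$, let $\chi_{\alpha,\gamma}$ be the lift of
$\chi_\alpha$ that is supported in $\gamma\widetilde U_\alpha$. For
$b\in\widetilde B$, put
\begin{equation}\label{eqn-Q}
Q(b)=\sum_{\alpha,\gamma}\chi_{\alpha,\gamma}(b)\,\rho(\gamma)_*Q_\alpha.
\end{equation}
This is a smooth family of cometrics on $F$, and it satisfies
$Q(\gamma b)=\rho(\gamma)_*Q(b)$.

Fix $b_0\in\widetilde B$. The supports of the functions
$\chi_{\alpha,\gamma}$ form a locally finite family of closed sets. So
on some neighborhood $U$ of $b_0$, the only nonzero terms in
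(\ref{eqn-Q}) are those for which
$b_0\in\operatorname{supp}(\chi_{\alpha,\gamma})$. For each such term,
$\tau(b_0)$ lies in the open star of $\rho(\gamma)_*Q_\alpha$. Hence
these vertices span a simplex, that is, they lie in the cone of a single
system. It follows that on $U$ we can write $Q(b)=\sum_e\ell_e(b)\,q_e$,
with smooth nonnegative weights.

Let $h_b$ be dual to $Q(b)$. Given a metric $g_B$ on $B$, lift it to
$\widetilde B$. The metric $g_B+\eps^2h_b$ on $\widetilde B\times F$ is
$\pi_1(B)$-invariant, so it descends to a metric $g_\eps$ on $M_\rho$.
Condition (2) of Definition \ref{def-collapsible} holds by construction.
Condition (3) follows from Lemma \ref{lem-nonneg} and the compactness of
$B$. Condition (1) follows by applying Proposition \ref{prop-estimate}
to finitely many compact sets whose images cover $B$.
\end{proof}

\begin{remark}
As $\eps\ra0$, the rescaled metrics $\eps^{-2}g_\eps$, based at a point
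over $b$, converge smoothly to the product $\R^{\dim B}\times(F,h_b)$.
So the local models, in the sense of \cite{Kleiner-Lott}, are smooth and
range over a compact family. The examples do not rely on any
degeneration of the fibers.
\end{remark}

For free groups, only the connected components of $\K(F)$ matter. Given
a vertex $Q_0$, let $\DD(Q_0)\subset\Diff(F)$ be the stabilizer of the
component that contains $Q_0$.

\begin{corollary}\label{cor-free}
Suppose that $\rho$ is a composition $\pi_1(B)\ra\Phi\ra\DD(Q_0)$, where
$\Phi$ is a free group. Then $M_\rho\ra B$ is collapsible.
\end{corollary}

\begin{proof}
Let $T$ be a Cayley tree of $\Phi$. As $T$ is contractible and
$\pi_1(B)$ acts freely on $\widetilde B$, there is an equivariant map
$\widetilde B\ra T$. To map $T$ equivariantly to $\K(F)$, send the base
vertex to $Q_0$. Send the edge of each free generator to a path from
$Q_0$ to its image under that generator, and extend by equivariance. Now
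apply Proposition \ref{prop-gluing}.
\end{proof}

\section{Powers of a Lie group}\label{sec-lie}

In this section $G$ is a compact connected Lie group, with a fixed
bi-invariant metric, and $F=\Hom(\FF_k,G)$. An automorphism $\phi$ acts
on $F$ by $x\mapsto x\circ\phi^{-1}$.

\subsection{The system of a marked graph}
Let $(\Ga,\nu)$ be a marked graph, with vertex set $V$ and edge set $E$.
Orient each edge $e$, and write $o(e)$ and $t(e)$ for its initial and
terminal vertices. A point $a\in G^E$ determines a homomorphism
$\pi_1(\Ga,\star)\ra G$, which sends the edge loop
$e_1^{\pm1}\cdots e_n^{\pm1}$ to $a_{e_1}^{\pm1}\cdots a_{e_n}^{\pm1}$.
Composing with $\nu$, we obtain a map
\begin{equation}
\pi_\Ga:G^E\ra F.
\end{equation}

\begin{lemma}\label{lem-graph}
The map $\pi_\Ga$ is a system. Its tensors $\{q_{\Ga,e}\}_{e\in E}$ do
not depend on the orientations of the edges.
\end{lemma}

\begin{proof}
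The group ${\mathcal G}=\{u\in G^V:u_\star=1\}$ acts on $G^E$ by
\begin{equation}
(u\cdot a)_e=u_{o(e)}\,a_e\,u_{t(e)}^{-1},
\end{equation}
and $\pi_\Ga$ is invariant. Choose a maximal tree $T\subset\Ga$ and let
$S\subset G^E$ be the submanifold where $a_e=1$ for all $e\in T$.
Solving for $u$ along the tree, starting from $\star$, one sees that the
action map ${\mathcal G}\times S\ra G^E$ is a diffeomorphism. The edges
outside of $T$ give a free basis of $\pi_1(\Ga,\star)$, so $\pi_\Ga$
restricts to a diffeomorphism $S\ra F$. Therefore $\pi_\Ga$ is a
surjective submersion, whose fibers are the ${\mathcal G}$-orbits.

The group ${\mathcal G}$ acts on each factor of $G^E$ separately, by
isometries. Hence each $b_e^*$ is invariant, and descends to $F$.
Reversing an edge composes $\pi_\Ga$ with the inversion of one factor,
which is also an isometry.
\end{proof}

\subsection{Collapsing a forest}
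The next lemma identifies a face of one cone with another cone.

\begin{lemma}\label{lem-forest}
Suppose that $\Ga'$ is obtained from $\Ga$ by collapsing a forest.
Identify its edge set $E'$ with the set of edges of $\Ga$ outside of the
forest. Then $q_{\Ga',e}=q_{\Ga,e}$ for each $e\in E'$.
\end{lemma}

\begin{proof}
Define $\iota:G^{E'}\ra G^E$ by putting $a_e=1$ for the edges of the
forest. Then $\pi_\Ga\circ\iota=\pi_{\Ga'}$. If $e\in E'$ then $d\iota$
carries $b_e^*$ to $b_e^*$. Hence for $a\in G^{E'}$,
\begin{equation}
q_{\Ga',e}(\pi_{\Ga'}(a))=d\pi_\Ga\big(b_e^*(\iota(a))\big)
=q_{\Ga,e}(\pi_{\Ga'}(a)).
\end{equation}
As $\pi_{\Ga'}$ is surjective, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-lie}}
To a marked graph $\Ga$, assign the cometric
\begin{equation}
Q_\Ga=\sum_{e\in E}q_{\Ga,e}.
\end{equation}
An isomorphism of marked graphs only permutes and inverts the factors of
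$G^E$, so this is a well-defined map from the vertices of
${\mathcal A}_k$ to the vertices of $\K(F)$. Since
$\pi_{\phi\cdot\Ga}=\phi\circ\pi_\Ga$, we have
$Q_{\phi\cdot\Ga}=\phi_*Q_\Ga$.

In a simplex of ${\mathcal A}_k$, all of the vertices are obtained by
collapsing forests in the largest one, say $\Ga$. By Lemma
\ref{lem-forest}, their cometrics lie in the cone of $\pi_\Ga$. We have
therefore constructed an $\Aut(\FF_k)$-equivariant simplicial map
\begin{equation}\label{eqn-spinemap}
{\mathcal A}_k\ra\K(F).
\end{equation}

Triangulate $B$. The group $\pi_1(B)$ permutes the simplices of
$\widetilde B$ freely, and ${\mathcal A}_k$ is contractible by Theorem
\ref{thm-spine}. So a $\rho$-equivariant map
$\widetilde B\ra{\mathcal A}_k$ can be built by induction over the
skeleta. Compose it with (\ref{eqn-spinemap}) and apply Proposition
\ref{prop-gluing}. This proves Theorem \ref{thm-lie}.

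\section{Powers of a sphere}\label{sec-spheres}

In this section $F=(S^m)^k$. Let $q_i$ be the unit round cometric of the
$i^{th}$ factor, and put $Q_0=\sum_iq_i$. We use the basis
$\{e_i\}_{i=1}^k$ of $H_m(F;\Z)$ given by the factors.

\subsection{Equivariant shears}

\begin{lemma}\label{lem-cheeger}
Let $K$ be a compact connected Lie group with a bi-invariant metric.
Suppose that $K$ acts on $F$ through homomorphisms
$\sigma_i:K\ra\SO(m+1)$, with Casimir tensor $q_K$. Then there is a
system on $F$ whose tensors are $q_K,q_1,\ldots,q_k$.
\end{lemma}

\begin{proof}
Fix $o\in S^m$. Normalize the bi-invariant metric of $\SO(m+1)$ so that
$u\mapsto uo$ is a Riemannian submersion to the unit sphere. Define
$\pi:K\times\SO(m+1)^k\ra F$ by
\begin{equation}
\pi(g,u_1,\ldots,u_k)=\big(\sigma_1(g)u_1o,\ldots,\sigma_k(g)u_ko\big).
\end{equation}
This is a surjective submersion. It carries the right-invariant vector
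fields of $K$ to the generators of the action, so it carries the
cometric of $K$ to $q_K$. As $\sigma_i(g)$ is an isometry, it carries
the cometric of the $i^{th}$ copy of $\SO(m+1)$ to $q_i$.
\end{proof}

In particular, $Q_0$ is a vertex of $\K(F)$. We write $\DD$ for
$\DD(Q_0)$. It contains the isometry group of $Q_0$.

\begin{lemma}\label{lem-shear}
Suppose that $k\ge2$ and that $A:S^m\ra\operatorname{O}(m+1)$ is a
smooth map. Suppose that there are a compact connected Lie group $K$ and
homomorphisms $\sigma_1,\sigma_1',\sigma_2:K\ra\SO(m+1)$ such that
\begin{enumerate}
\item $\sigma_2(K)$ is transitive on $S^m$, and
\item $A(\sigma_2(g)y)\,\sigma_1(g)=\sigma_1'(g)\,A(y)$ for all $g\in K$
and $y\in S^m$.
\end{enumerate}
Then $\DD$ contains the diffeomorphism
\begin{equation}
\alpha(x_1,x_2,\ldots,x_k)=(A(x_2)x_1,x_2,\ldots,x_k).
\end{equation}
\end{lemma}

\begin{proof}
Consider the two actions of $K$ on $F$ that are given on the first two
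factors by $(\sigma_1,\sigma_2)$ and by $(\sigma_1',\sigma_2)$, and are
trivial on the others. Let $q_K$ and $q_K'$ be their Casimir tensors.
Put
\begin{equation}
Q=q_K+\sum_{i\ne2}q_i,\qquad Q'=q_K'+\sum_{i\ne2}q_i.
\end{equation}
A null covector for $Q$ vanishes on every factor but the second. By (1),
it vanishes on the second factor too. Hence $Q$ is positive definite,
and likewise so is $Q'$. By Lemma \ref{lem-cheeger}, each of $Q$ and
$Q'$ lies in a common cone with $Q_0$.

By (2), $\alpha$ intertwines the two actions, so $\alpha_*q_K=q_K'$. If
$i\ne2$ then $\alpha$ maps the slices in the $i^{th}$ direction
isometrically to one another, so $\alpha_*q_i=q_i$. Thus $\alpha_*Q=Q'$.
Since $Q$ and $Q'$ both lie in the component of $Q_0$, that component is
preserved by $\alpha$.
\end{proof}

\subsection{The action on homology}
Let $\OO'\subset\OO$ be the image of $\DD$ in $\GL_k(\Z)$. It contains
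the signed permutation matrices, as these are induced by isometries of
$Q_0$.

\begin{lemma}\label{lem-image}
We have $\OO'=\OO$.
\end{lemma}

\begin{proof}
We can assume that $k\ge2$. There are three cases.

{\em Case 1. $m$ is even.} If $z_1,\ldots,z_k$ is the standard basis of
$H^m(F;\Z)$ then
\begin{equation}
\Big(\sum_ja_jz_j\Big)^2=2\sum_{i<j}a_ia_j\,z_iz_j.
\end{equation}
So the classes of square zero are the multiples of the $z_j$'s, and
$\OO$ consists of signed permutation matrices.

{\em Case 2. $m\in\{1,3,7\}$.} Think of $S^m$ as the unit sphere in the
complex numbers, the quaternions or the octonions. Put $A(y)x=xy$. Let
$K$ be the identity component of the group of triples
$(\sigma_1,\sigma_2,\sigma_1')\in\SO(m+1)^3$ that satisfy
\begin{equation}
(\sigma_1x)(\sigma_2y)=\sigma_1'(xy)
\end{equation}
for all $x$ and $y$. Then condition (2) of Lemma \ref{lem-shear} holds.
The Moufang identity $(ux)(yu)=u(xy)u$ shows that for each $u\in S^m$,
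there is an element of $K$ for which $\sigma_2$ is right multiplication
by $u$. So condition (1) holds as well.

The resulting map $\alpha$ sends $e_2$ to $e_1+e_2$ and fixes the other
basis elements. This matrix and the signed permutation matrices generate
$\GL_k(\Z)$.

{\em Case 3. $m$ is odd and $m\notin\{1,3,7\}$.} Let $A(y)$ be the
reflection $x\mapsto x-2\langle x,y\rangle y$. Lemma \ref{lem-shear}
applies, with $K=\SO(m+1)$ and with all three homomorphisms equal to the
identity.

Fix $x\in S^m$ and consider the map $y\mapsto A(y)x$. The preimage of
$-x$ is $\{x,-x\}$. At $y=x$ the map has the same local degree as the
antipodal map, which is $1$ because $m$ is odd. The map is even, so its
local degree at $y=-x$ is also $1$. Hence it has degree $2$, and
\begin{equation}
\alpha_*e_1=-e_1,\qquad\alpha_*e_2=2e_1+e_2.
\end{equation}
Using the signed permutations, we conclude that $\OO'$ contains the
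matrices of all row operations that add an even multiple of one row to
another.

We claim that these, along with the signed permutations, generate all
matrices in $\GL_k(\Z)$ that are congruent modulo $2$ to a permutation
matrix. It suffices to consider a matrix that is congruent to the
identity. In the first column, let $a$ be the top entry and let $b$ be
another entry. Then $a$ is odd and $b$ is even, so $|a|\ne|b|$. If
$b\ne0$ then adding $\pm2$ times the smaller one to the larger one
decreases $|a|+|b|$. In this way we reduce the first column to $\pm e_1$.
By induction we can make the complementary block diagonal, with entries
$\pm1$. The remaining entries of the first row are even, and can then be
cleared. This proves the claim.

Conversely, suppose that a matrix is induced by a homotopy equivalence
of $F$. Two entries $a,b$ in the same row give the bidegree of a map
$S^m\times S^m\ra S^m$. The existence of this map implies that
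$ab\,[\iota_m,\iota_m]=0$, where $[\iota_m,\iota_m]$ is the Whitehead
square. The latter has order exactly two, by Adams' theorem
\cite{Adams}. So each row has at most one odd entry. As the matrix is
invertible modulo $2$, it is congruent to a permutation matrix.
\end{proof}

\subsection{Proof of Theorem \ref{thm-spheres}}
Write $\theta$ as a composition $\pi_1(B)\ra\Phi\ra\OO$, with $\Phi$
free. By Lemma \ref{lem-image}, the second homomorphism lifts to $\DD$.
This gives a homomorphism $\rho:\pi_1(B)\ra\DD$ which induces $\theta$
on $H_m(F;\Z)$. By Corollary \ref{cor-free}, the bundle $M_\rho\ra B$ is
collapsible. This proves Theorem \ref{thm-spheres}.

\section{Application to seven-dimensional manifolds}\label{sec-seven}

We now prove Theorem \ref{thm-seven}.

(1). A bundle over $S^1$ is the mapping torus of a diffeomorphism, and
its isomorphism type only depends on the isotopy class of that
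diffeomorphism. By Theorem \ref{thm-fried}, we can take the
diffeomorphism to be a word map. Then Theorem \ref{thm-lie} applies,
with $G=S^3$ and $k=2$.

(2). The homotopy groups of $M$ are finitely generated. The theorem of
Browder and Levine \cite{Browder-Levine} says that a closed manifold of
dimension at least six, with infinite cyclic fundamental group and
finitely generated homotopy groups, fibers smoothly over $S^1$ with a
simply connected fiber. In our case the fiber is a closed $6$-manifold
which is homotopy equivalent to $S^3\times S^3$. A closed $2$-connected
$6$-manifold is diffeomorphic to $S^6$ or to a connected sum of copies
of $S^3\times S^3$ \cite{Smale}. Hence the fiber is $S^3\times S^3$, and
we can apply (1).

(3). The product cometric is $Q_\Ga$, where $\Ga$ is the rose with its
standard marking. Let $\phi$ be a word map. As ${\mathcal A}_2$ is
connected, (\ref{eqn-spinemap}) gives an edge path in
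$\K(S^3\times S^3)$ from $Q_\Ga$ to $\phi_*Q_\Ga$. Each edge of this
path determines a linear segment in a cone. By Lemma \ref{lem-nonneg},
we get a path of nonnegatively curved metrics. An arbitrary
diffeomorphism $f$ is isotopic to some $\phi$, and the isotopy continues
the path to $f_*Q_\Ga$. This proves Theorem \ref{thm-seven}.

\begin{remark}
The group $\Theta_7$ injects into $\pi_0\Diff(S^3\times S^3)$, as the
group of diffeomorphisms supported in a disk \cite{Kreck}. By the
Alexander trick, such a diffeomorphism is topologically isotopic to the
identity. So Theorem \ref{thm-seven} gives $28$ collapsible
$S^3\times S^3$-bundles over $S^1$ that are topologically trivial, only
one of which is smoothly trivial.
\end{remark}

\section{The length of the base}\label{sec-length}

In this section we prove Proposition \ref{prop-length}. Let $M$ be the
mapping torus. We fix a small $\delta>0$, and write $\Psi$ for various
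positive quantities that tend to zero with $\delta$.

By the fibration theorem \cite{Yamaguchi}, for a metric that is far
enough out in the sequence, there is a fibration $p$ from $M$ to the
circle of length $L$ such that
\begin{equation}
(1+\delta)^{-1}\le|dp|\le1+\delta.
\end{equation}
Its fibers are connected and have diameter at most $\delta$ in $M$. As
$\pi_1(M)\cong\Z$, the map $p$ induces an isomorphism on fundamental
groups. Let $\widetilde p:\widetilde M\ra\R$ be a lift to the universal
covers, and let $T$ be the deck transformation with
$\widetilde p\circ T=\widetilde p+L$. The fibers of $\widetilde p$ also
have diameter at most $\delta$ in $\widetilde M$, since a short path
with endpoints in one fiber of $p$ projects to a contractible loop.

The action of $T^*$ on $H^j(\widetilde M;\C)\cong H^j(F;\C)$ is that of
$f^*$ or of its inverse. We are free to reverse the orientation of $\R$.
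So it suffices to show that if $\mu$ is an eigenvalue of $T^*$, with
$|\mu|<1$, then $-\log|\mu|\le jL+\Psi$.

\begin{lemma}\label{lem-eigenform}
There is a closed $j$-form $\omega$ on $\widetilde M$ which is not exact
and satisfies $T^*\omega=\mu\omega$.
\end{lemma}

\begin{proof}
Let $\omega_0$ represent an eigenvector, and write
$T^*\omega_0-\mu\omega_0=d\eta$. Decompose $\eta$ as $\eta_-+\eta_+$,
where $\eta_-$ is supported in $\{\widetilde p\le1\}$ and $\eta_+$ is
supported in $\{\widetilde p\ge0\}$. The sums in
\begin{equation}
\zeta=-\sum_{n\ge0}\mu^{-n-1}(T^*)^n\eta_-
+\sum_{n\ge1}\mu^{n-1}(T^*)^{-n}\eta_+
\end{equation}
are locally finite, and $T^*\zeta-\mu\zeta=\eta$. Put
$\omega=\omega_0-d\zeta$.
\end{proof}

By the compactness of $M$, we have
\begin{equation}\label{eqn-decay}
|\omega|\le\text{const.}\,|\mu|^{\widetilde p/L}.
\end{equation}
Choose a smooth singular cycle $z$ with $\int_z\omega\ne0$, and choose
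$R>2$ so that $\coth(R-1)\le1+\delta$. Let $q$ be a point with
$\widetilde p(q)$ so negative that $z$ lies in
\begin{equation}
\Omega=\{x:\widetilde p(x)>\widetilde p(q),\;d(q,x)>R\}.
\end{equation}
By Hessian comparison, the distance function $d_q$ is
$(1+\delta)$-concave on the unit neighborhood of $\Omega$. Let $\Phi_t$
be its gradient flow \cite{Petrunin,KPT}. The function $d_q$ is
nondecreasing along the flow, and is at most $\delta$ on the fiber
through $q$. Hence the flow preserves $\Omega$. On $\Omega$, the map
$\Phi_t$ is locally $e^{(1+\delta)t}$-Lipschitz.

\begin{lemma}\label{lem-speed}
On $\Omega$, we have $|\nabla d_q|\ge1-\Psi$.
\end{lemma}

\begin{proof}
Given $x\in\Omega$, put $r=\sqrt\delta$. Follow a horizontal curve from
$x$ to a point $y$ with $\widetilde p(y)=\widetilde p(x)+r$. Then
$d(x,y)\le(1+\delta)r$. Any path from $q$ to $y$ crosses the fiber
through $x$, so
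\begin{equation}
d_q(y)-d_q(x)\ge(1+\delta)^{-1}r-\delta.
\end{equation}
On the other hand, the concavity bound gives
\begin{equation}
d_q(y)-d_q(x)\le|\nabla d_q|(x)\,d(x,y)+d(x,y)^2.
\end{equation}
The lemma follows by combining these.
\end{proof}

Along the flow, $d_q$ increases at the rate $|\nabla d_q|^2$. Also
$d_q\le(1+\delta)(\widetilde p-\widetilde p(q))+\delta$ on $\Omega$.
Therefore $\widetilde p\ge(1-\Psi)t-\text{const.}$ on the Lipschitz
cycle $\Phi_t(z)$. This cycle is homologous to $z$. Using
(\ref{eqn-decay}), we obtain
\begin{equation}
0<\Big|\int_z\omega\Big|=\Big|\int_{\Phi_t(z)}\omega\Big|
\le\text{const.}\,e^{j(1+\delta)t}\,|\mu|^{(1-\Psi)t/L},
\end{equation}
with a constant that is independent of $t$. Taking $t\ra\infty$ gives
$-(1-\Psi)\log|\mu|\le j(1+\delta)L$. As $\delta$ was arbitrary, this
proves Proposition \ref{prop-length}.

\begin{thebibliography}{99}

\bibitem{Adams} J.~F. Adams,
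{\em On the non-existence of elements of Hopf invariant one},
Ann. of Math. 72 (1960).

\bibitem{Baez} J.~Baez,
{\em Spin networks in gauge theory}, Adv. Math. 117 (1996).

\bibitem{Browder-Levine} W.~Browder and J.~Levine,
{\em Fibering manifolds over a circle}, Comment. Math. Helv. 40 (1966).

\bibitem{Cheeger} J.~Cheeger,
{\em Some examples of manifolds of nonnegative curvature},
J. Differential Geom. 8 (1973).

\bibitem{CFG} J.~Cheeger, K.~Fukaya and M.~Gromov,
{\em Nilpotent structures and invariant metrics on collapsed manifolds},
J. Amer. Math. Soc. 5 (1992).

\bibitem{Culler-Vogtmann} M.~Culler and K.~Vogtmann,
{\em Moduli of graphs and automorphisms of free groups},
Invent. Math. 84 (1986).

\bibitem{Fried} D.~Fried,
{\em Word maps, isotopy and entropy},
Trans. Amer. Math. Soc. 296 (1986).

\bibitem{Fukaya-Yamaguchi} K.~Fukaya and T.~Yamaguchi,
{\em The fundamental groups of almost nonnegatively curved manifolds},
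Ann. of Math. 136 (1992).

\bibitem{Hatcher} A.~Hatcher,
{\em Homological stability for automorphism groups of free groups},
Comment. Math. Helv. 70 (1995).

\bibitem{Hatcher-Vogtmann} A.~Hatcher and K.~Vogtmann,
{\em Cerf theory for graphs}, J. London Math. Soc. 58 (1998).

\bibitem{KPT} V.~Kapovitch, A.~Petrunin and W.~Tuschmann,
{\em Nilpotency, almost nonnegative curvature, and the gradient flow on
Alexandrov spaces}, Ann. of Math. 171 (2010).

\bibitem{Kapovitch-Wilking} V.~Kapovitch and B.~Wilking,
{\em Structure of fundamental groups of manifolds with Ricci curvature
bounded below}, arXiv:1105.5955.

\bibitem{Kleiner-Lott} B.~Kleiner and J.~Lott,
{\em Locally collapsed 3-manifolds}, Ast\'erisque 365 (2014).

\bibitem{Kreck} M.~Kreck,
{\em Isotopy classes of diffeomorphisms of $(k-1)$-connected
almost-parallelizable $2k$-manifolds},
in Algebraic Topology, Aarhus 1978, Lecture Notes in Math. 763,
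Springer (1979).

\bibitem{Krylov} N.~Krylov,
{\em On the Jacobi group and the mapping class group of
$S^3\times S^3$}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{Lott} J.~Lott,
{\em Collapsing with a lower bound on the curvature operator},
Adv. Math. 256 (2014).

\bibitem{Lucas-Saeki} L.~A. Lucas and O.~Saeki,
{\em Diffeomorphisms of a product of spheres and embedded spheres},
Topology Appl. 123 (2002).

\bibitem{ONeill} B.~O'Neill,
{\em The fundamental equations of a submersion},
Michigan Math. J. 13 (1966).

\bibitem{Petrunin} A.~Petrunin,
{\em Semiconcave functions in Alexandrov's geometry},
Surveys in Differential Geometry XI, International Press (2007).

\bibitem{Smale} S.~Smale,
{\em On the structure of $5$-manifolds}, Ann. of Math. 75 (1962).

\bibitem{Verjovsky} A.~Verjovsky,
{\em Quaternionic extensions of hyperbolic toral automorphisms},
arXiv:2608.08252.

\bibitem{Yamaguchi} T.~Yamaguchi,
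{\em Collapsing and pinching under a lower curvature bound},
Ann. of Math. 133 (1991).

\end{thebibliography}

\end{document}
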